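\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Obstacle problems without convexity]{Free boundary regularity for obstacle problems with non-convex fully nonlinear operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Free boundary, obstacle problem, Isaacs equations, partial regularity, generic regularity.}
\subjclass[2020]{35R35, 35J60, 35K55, 35B65.}

\begin{abstract}
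We consider elliptic and parabolic obstacle problems for an arbitrary uniformly elliptic operator, which need not be convex, concave or differentiable. For solutions that increase strictly in time, or in a parameter, we prove that the free boundary is a Lipschitz graph and that it is regular outside a closed subset of codimension at least $\vep>0$. Regular means $C^{1,\alpha}$ in general, and $C^\infty$ for smooth operators. In the plane there are no singular points at almost every time. This gives Schaeffer's generic regularity for every uniformly elliptic operator in two dimensions.
\end{abstract}

\maketitle

\section{Introduction}
The obstacle problem and its evolutionary version, the Stefan problem, ask for a function $u\ge0$ such that
\[
\Delta u=\chi_{\{u>0\}},\qquad\text{respectively}\qquad \partial_tu-\Delta u=-\chi_{\{u>0\}},\quad\partial_tu\ge0 .
\]
By the work of Caffarelli \cite{C77,C98} and Kinderlehrer and Nirenberg \cite{KN}, the free boundary $\partial\{u>0\}$ is smooth outside a closed singular set, and at singular points $u$ is asymptotic to a quadratic polynomial. The singular set can be the whole free boundary, but Schaeffer \cite{Sch} conjectured that it is empty for generic data. Along increasing families of solutions this was proved by Monneau \cite{Mon} for $n=2$, by Figalli, Ros-Oton and Serra \cite{FRS} for $n\le4$, and by Kim \cite{Kim} for $n=5$. For the parabolic singular set see \cite{FRS2,MR}.

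A large part of this theory is available when the Laplacian is replaced by a \emph{convex} fully nonlinear operator $F$. Regular points were treated by Lee \cite{Lee} and by Figalli and Shahgholian \cite{FS1,FS2}, singular points by Savin and Yu \cite{SY}, and the parabolic problem by Audrito and Kukuljan \cite{AK}. This leaves out optimal stopping under worst-case volatility, where $F$ is concave, and stochastic games with stopping, where $F$ is an Isaacs operator. The following question is therefore natural:
\[
\text{Is the free boundary regular at most points when $F$ is not convex?}
\]
To our knowledge it has remained open. Without convexity one has growth and porosity estimates (see \cite{Ric} for results of this type). One also has boundary Harnack inequalities that improve a free boundary already known to be flat and Lipschitz \cite{AKS,RT}. Even for concave $F$, the recent classification of global solutions by Cao and Li \cite{CL} has to assume that the solution is convex when $n\ge3$.

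The classical description of blow-ups is in fact false in this generality. Nadirashvili, Tkachev and Vl\u{a}du\c{t} \cite{NTV} found a $2$-homogeneous non-polynomial solution $w$ of a uniformly elliptic equation $G(D^2w)=0$ in $\R^5$. For large $m$, the function $w+m|x|^2$ solves an obstacle problem for the operator $G(\cdot-2mI)-G(-2mI)$. It is its own blow-up, and it is neither a polynomial nor a half-space solution.

In this paper we answer the question for increasing solutions of
\begin{equation}\label{eq:P}
\min\big\{\theta\,\partial_tu-F(D^2u,x)+f(x),\ u\big\}=0,\qquad\partial_tu\ge0\qquad\text{in }\Omega\times I .
\end{equation}
Here $\Omega\subset\R^n$ is open, $n\ge2$, $I$ is an open interval and $\theta\in\{0,1\}$. For $\theta=1$ this is the parabolic obstacle problem. For $\theta=0$ it is a nondecreasing family of solutions of the elliptic one, which we take to be locally Lipschitz in $t$. Our only assumptions on the data are
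\begin{equation}\label{eq:H}
\begin{cases}
\M^-(M-N)\le F(M,x)-F(N,x)\le\M^+(M-N),\\
F(0,x)=0,\qquad\lambda\le f\le\Lambda,\\
|F(M,x)-F(M,y)|+|f(x)-f(y)|\le L|x-y|,
\end{cases}
\end{equation}
where $\M^\pm$ are the Pucci operators with constants $0<\lambda\le\Lambda$. A problem with a uniformly elliptic operator $G$ and an obstacle $\varphi\in C^{2,1}$ with $G(D^2\varphi)<0$ takes this form locally once $\varphi$ is subtracted.

We say that $u$ is \emph{strictly increasing} if every point of $\{u>0\}$ has a neighbourhood in which $\partial_tu$ is bounded below a.e.\ by a positive constant. For $\theta=1$ this just means that $\partial_tu>0$ in $\{u>0\}$.

\subsection{General strategy and main results}
We start from an idea of Audrito and Kukuljan \cite[Lemmas 9.1 and 9.2]{AK}. They apply an ``almost positivity'' lemma to $A\partial_tu\pm\partial_iu$ and obtain
\begin{equation}\label{eq:key}
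|\nabla u|\le A\,\partial_tu
\end{equation}
near every free boundary point, singular or not. The free boundary is then a Lipschitz graph $t=\tau(x)$, and a bound for the singular set in space-time yields a better bound at almost every time.

Convexity of $F$ enters their argument twice. It makes a combination of $u$ and a paraboloid into a barrier for the linearised equation. It also makes second derivatives into supersolutions, which is what controls blow-ups and singular points. We replace these tools as follows.

\smallskip

$\bullet$ The gradient itself serves as the barrier. We show that an inequality $z\ge|\nabla u|-\eta$, for a solution $z$ of the linearised equation, improves from one scale to the next with a summable loss in the coefficient of $|\nabla u|$ (Lemma \ref{lem:AP}).

$\bullet$ We classify only those blow-ups that vanish on a half-space. This shows that the point where the free boundary first reaches a ball is regular. Doing this for many concentric balls, and trapping $u$ between two of the times so obtained, we find that the singular set is porous.

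$\bullet$ In the plane, Lemma \ref{lem:AP} divides the constant in \eqref{eq:key} by a large factor each time the singular set changes direction. This outweighs the length gained by turning, and leads to a Sard-type theorem for $\tau$.

\smallskip

We write $\Gamma$ for the free boundary, and $E_t$ for the slice at time $t$ of a set $E\subset\R^{n+1}$. A point of $\Gamma$ is \emph{regular} if some blow-up at that point vanishes on a half-space. The other points form the \emph{singular set} $\Sigma$.

\begin{thm}\label{thm:1}
Let $u$ solve \eqref{eq:P}, with $F,f$ as in \eqref{eq:H}.
\begin{enumerate}
\item[(i)] The regular points form a relatively open subset of $\Gamma$. At each of them the blow-up is unique and equals $\frac a2(x\cdot\nu)_+^2$ for some $a>0$ and $|\nu|=1$.
\item[(ii)] Near a regular point $(x_0,t_0)$, the set $\Gamma_{t_0}$ is a $C^{1,\alpha}$ hypersurface, and so is $\Gamma$ if $\theta=1$. Here $\alpha=\alpha(n,\lambda,\Lambda)>0$. If $F$ and $f$ are $C^\infty$, these hypersurfaces are $C^\infty$.
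\item[(iii)] For every $t$, regular points are dense in the boundary of the interior of $\{u(\cdot,t)=0\}$.
\end{enumerate}
\end{thm}

Our main result is a partial regularity theorem. It can be seen as a free boundary counterpart of the interior theorem of Armstrong, Silvestre and Smart \cite{ASS}.

\begin{thm}\label{thm:2}
There is $\vep=\vep(n,\lambda,\Lambda)\in(0,1)$ such that the following holds. Let $u$ be a strictly increasing solution of \eqref{eq:P}, with $F,f$ as in \eqref{eq:H}. Then $\Gamma$ is locally a Lipschitz graph $t=\tau(x)$, and
\[
\dim_\HH\Sigma\le n-\vep .
\]
For a.e.\ $t$, the set $\Gamma_t$ has locally finite $\HH^{n-1}$ measure and
\[
\dim_\HH\Sigma_t\le n-1-\vep .
\]
\end{thm}

In the plane the singular set disappears altogether at almost every time.

\begin{thm}\label{thm:3}
Let $n=2$ and let $u$ solve \eqref{eq:P}, with $F,f$ as in \eqref{eq:H}. Then every blow-up at a singular point is a quadratic polynomial. If $u$ is strictly increasing, then $\Sigma_t=\emptyset$ for a.e.\ $t$.
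\end{thm}

\begin{cor}\label{cor:4}
Let $\Omega$ be bounded and smooth, and let $\psi\ge0$ be continuous on $\partial\Omega$. For $t>0$, let $u^t$ solve $\min\{f-F(D^2u^t,x),u^t\}=0$ in $\Omega$ with $u^t=\psi+t$ on $\partial\Omega$. For a.e.\ $t$, the free boundary of $u^t$ is $C^{1,\alpha}$ outside a closed set of dimension at most $n-1-\vep$. This set is empty if $n=2$.
\end{cor}

Exceptional times do occur. Take $\theta=0$, $F=\operatorname{tr}$ and $f=1$, and let $u=\frac12(|x_n|+t)_+^2$ for $t\le0$ and $u=\frac12x_n^2+t$ for $t\ge0$. Then $\Sigma_0=\Gamma_0$ is a hyperplane. The same example shows that $\dim_\HH\Sigma$ can equal $n-1$. We do not know whether $n-1$ is an upper bound for all $F$. For a single solution of the elliptic problem in dimension $n\ge3$, Theorem \ref{thm:1} is all that we obtain.

\subsection{Structure of the paper}
Sections \ref{sec:not} and \ref{sec:pre} fix the notation and list the results we quote. Section \ref{sec:est} contains the basic estimates, and Section \ref{sec:AP} the almost positivity lemma. Blow-ups that vanish on a half-space are classified in Section \ref{sec:bu}. Theorem \ref{thm:1} is proved in Section \ref{sec:reg}, and the other results in Section \ref{sec:sing}.

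\section{Notations and definitions}\label{sec:not}
\subsection{Notations}
Points are written $X=(x,t)$, with $x=(x',x_n)$. We set
\[
Q_r(X)=B_r(x)\times(t-r^2,t+r^2),\qquad Q_r^-(X)=B_r(x)\times(t-r^2,t],
\]
and omit $X$ when it is the origin. The symbol $\nabla$ is the gradient in space, and $\nabla_{x,t}$ the full gradient. For $\xi=(e,s)\in\R^{n+1}$ we write $\partial_\xi=e\cdot\nabla+s\partial_t$. The Pucci operators are
\[
\M^+(M)=\Lambda\operatorname{tr}M^+-\lambda\operatorname{tr}M^-,\qquad\M^-(M)=-\M^+(-M).
\]
A constant is \emph{universal} if it depends only on $n$, $\lambda$ and $\Lambda$.

\subsection{Definitions}
All equations are understood in the viscosity sense. Thus a solution of \eqref{eq:P} with $\theta=1$ is a continuous function $u\ge0$, nondecreasing in $t$, which is a supersolution of
\begin{equation}\label{eq:E}
\partial_tu-F(D^2u,x)=-f(x)
\end{equation}
everywhere and a solution in $\{u>0\}$. Its free boundary is $\Gamma=\partial\{u>0\}\cap(\Omega\times I)$. The \emph{rescalings}
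\[
u_{X_0,r}(x,t)=r^{-2}u(x_0+rx,t_0+r^2t)
\]
solve a problem of the same type, with $L$ replaced by $rL$. A \emph{blow-up} at $X_0\in\Gamma$ is a locally uniform limit of $u_{X_0,r_k}$ with $r_k\to0$.

\begin{defi}
For $\eta\ge0$, we write $z\in S(\eta)$ in an open set if $z$ is continuous there and
\[
\partial_tz-\M^+(D^2z)\le\eta,\qquad\partial_tz-\M^-(D^2z)\ge-\eta .
\]
\end{defi}

\begin{defi}
We write $u\in\PP_r(X_0)$ if $u$ solves \eqref{eq:P} with $\theta=1$ in $Q_r(X_0)$, for some $F,f$ satisfying \eqref{eq:H} with $Lr\le1$, and
\begin{equation}\label{eq:class}
0\le\partial_tu\le1,\qquad|\nabla u|^2\le Ku\qquad\text{in }Q_r(X_0).
\end{equation}
The universal constant $K\ge1$ is fixed in Lemma \ref{lem:grad}. A \emph{global solution} is a function of $x\in\R^n$ alone that solves \eqref{eq:P} with $F,f$ independent of $x$ and satisfies \eqref{eq:class}.
\end{defi}

When $\theta=0$, we regard each slice $u(\cdot,t_0)$ as a time-independent solution of the problem with $\theta=1$. Rescalings, blow-ups and the classes $\PP_r$ at $(x_0,t_0)$ then refer to this slice. With this convention, only the case $\theta=1$ needs to be considered unless we say otherwise.

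\section{Preliminaries}\label{sec:pre}
None of the results quoted here requires convexity. The first follows from the comparison theory of \cite{CIL}; see also \cite[Theorem 5.3]{CC}.

\begin{lem}\label{lem:diff}
If $u_1$ is a subsolution and $u_2$ a supersolution of \eqref{eq:E}, then $w(x,t)=u_1(x+e,t+s)-u_2(x,t)$ satisfies $\partial_tw-\M^+(D^2w)\le L|e|$.
\end{lem}

The next statement collects the Krylov--Safonov estimates \cite{IS,W}. We also use their elliptic versions \cite{CC}.

\begin{thm}\label{thm:KS}
Let $v\ge0$ be continuous in $Q_r^-(X)$.
\begin{enumerate}
\item[(a)] If $v\in S(\eta)$, then $\sup_{B_{r/2}(x)}v(\cdot,t-r^2/4)\le C(v(X)+\eta r^2)$.
\item[(b)] Suppose that $\partial_tv-\M^-(D^2v)\ge-\eta$, and that $v\ge m$ on a subset of $Q^-_{r/2}(X)$ of measure at least $\mu r^{n+2}$. Then $v(X)\ge\gamma m-\eta r^2$, where $\gamma=\gamma(\mu,n,\lambda,\Lambda)\in(0,1)$.
\item[(c)] If $\partial_tv-\M^+(D^2v)\le0$, then $v(X)\le Cr^{-n-2}\|v\|_{L^1(Q_r^-(X))}$.
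\end{enumerate}
Moreover, functions in $S(\eta)$ satisfy interior H\"older estimates, and solutions of \eqref{eq:E} satisfy interior H\"older estimates for $\nabla_{x,t}u$.
\end{thm}

For smooth operators we need Savin's small perturbation theorem \cite{Sav}, in the parabolic form due to Y.~Wang \cite{YW}.

\begin{thm}\label{thm:small}
Let $F,f$ be smooth, and let $\varphi$ be a smooth solution of \eqref{eq:E} in $\overline{Q_1^-}$. There is $\mu>0$ such that every viscosity solution $v$ with $|v-\varphi|\le\mu$ in $Q_1^-$ is classical in $Q_{1/2}^-$, with $D^2v$ and $\partial_tv$ H\"older continuous. The constant $\mu$ and the H\"older bounds depend only on $n,\lambda,\Lambda$ and on local bounds for finitely many derivatives of $F$, $f$ and $\varphi$.
\end{thm}

Finally we recall Nirenberg's planar theory \cite{Nir}; see \cite[Chapter 4]{FR}.

\begin{thm}\label{thm:Nir}
Let $n=2$, and let $F,f$ be independent of $x$. Viscosity solutions of $F(D^2v)=f$ satisfy interior $C^{2,\alpha}$ estimates, and $\partial_{ee}v$ obeys the strong minimum principle for every $e$.
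\end{thm}

For smooth $F$, the reason is that $\partial_{ee}v$ solves a uniformly elliptic equation in divergence form. The H\"older estimate and the Harnack inequality for it pass to general $F$ by approximation.

\section{Non-degeneracy and $C^1$ estimates}\label{sec:est}
Here we show that every solution belongs to a class $\PP_r$ near its free boundary.

\begin{prop}\label{prop:C1}
Let $u$ solve \eqref{eq:P} with $\theta=1$. Then $u\in C^1$, $\nabla_{x,t}u=0$ on $\{u=0\}$, and for every $\xi=(e,s)$
\begin{equation}\label{eq:lin}
\partial_\xi u\in S(L|e|)\quad\text{in }\{u>0\}.
\end{equation}
Every $X_0\in\Gamma$ has an $r>0$ such that $u\in\PP_r(X_0)$. Furthermore, there is a universal modulus of continuity $\omega$ such that $\partial_tu\le\omega(r)$ in $Q_r$ whenever $u\in\PP_1$ and $u(0,0)=0$.
\end{prop}

We need two lemmas.

\begin{lem}\label{lem:nondeg}
Let $c_0=\lambda/(4n\Lambda)$. If $X\in\overline{\{u>0\}}$ and $\overline{B_r(x)}\subset\Omega$, then
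\[
\max_{\partial B_r(x)}u(\cdot,t)\ge u(X)+c_0r^2 .
\]
In particular $\Gamma_t=\partial\{u(\cdot,t)>0\}\cap\Omega$.
\end{lem}
\begin{proof}
A function of $x$ that touches $u(\cdot,t)$ from above also lies above $u$ at earlier times. Hence $\M^+(D^2u(\cdot,t))\ge\lambda$ in $\{u(\cdot,t)>0\}$. If $u(X)>0$, the maximum of $u(\cdot,t)-c_0|\cdot-x|^2$ over $\overline{B_r(x)}$ is positive. It cannot be attained inside the ball, because $\M^+(2c_0I)<\lambda$. The general case follows by continuity.
\end{proof}

\begin{lem}\label{lem:grad}
Let $u(X)=\rho^2>0$ with $L\rho\le1$, and assume that $u$ solves \eqref{eq:P} with $0\le\partial_tu\le K_1$ in $Q^-_{2\rho}(X)$. Then $|\nabla u(X)|^2\le K_2u(X)$, where $K_2\ge1$ depends only on $K_1,n,\lambda,\Lambda$. We let $K$ be the value of $K_2$ for $K_1=1$.
\end{lem}
\begin{proof}
The slice $v=u(\cdot,t)\ge0$ satisfies $\M^+(D^2v)\ge0$, by the previous proof. If $\phi$ touches $v$ from below, then $\phi(y)+K_1(s-t)\le u(y,s)$ for $s\le t$. So $\M^-(D^2v)\le\Lambda+K_1$. The elliptic Harnack inequality and H\"older estimate give $\frac34\rho^2\le v\le C\rho^2$ in $B_{c\rho}(x)$. For a smaller $c$ it follows that $\frac12\rho^2\le u\le C\rho^2$ in $Q^-_{c\rho}(X)$. There $u$ solves \eqref{eq:E}, and the interior gradient estimate gives $|\nabla u(X)|\le C\rho$.
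\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:C1}]
For $h>0$ let $v_h=(u(x,t+h)-u(x,t))/h\ge0$. Where $v_h>0$ we have $u(x,t+h)>0$. Thus Lemma \ref{lem:diff} gives $\partial_tv_h-\M^+(D^2v_h)\le0$, first on $\{v_h>0\}$ and then everywhere. Since
\begin{equation}\label{eq:int}
\int_{t_1}^{t_2}v_h(x,t)\,dt\le u(x,t_2+h),
\end{equation}
Theorem \ref{thm:KS}(c) bounds $v_h$ locally, uniformly in $h$. So near any point of $\{u=0\}$ we have $\partial_tu\le K_1$ and, by Lemma \ref{lem:grad}, $|\nabla u|^2\le K_2u$. Applying Lemma \ref{lem:diff} to difference quotients in $\{u>0\}$ gives \eqref{eq:lin}.

To see that $\partial_tu$ vanishes continuously, we follow \cite{CF} and \cite[Lemma 6.3]{AK}. Let $u(0,0)=0$, and let $m(r)$ be the essential supremum of $\partial_tu$ in $Q_r$. Fix $b>0$ and suppose that $m(r)\ge b$. Since $u(x,t)\le K_2|x|^2/4$ for $t\le0$, \eqref{eq:int} shows that for small $h$ the average of $v_h$ over
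\[
E=B_{\beta r}\times\big(-\tfrac{r^2}{32},-\tfrac{r^2}{64}\big)
\]
is at most $16K_2\beta^2$. Choose $\beta\le\frac18$ so that this is at most $b/4$. Then $v_h\le m(r)/2$ on half of $E$. For $X\in Q_{r/8}$ we have $E\subset Q^-_{r/4}(X)$, and we apply Theorem \ref{thm:KS}(b) to $m(r)-v_h$ in $Q^-_{r/2}(X)$. This gives $m(r/8)\le(1-\gamma/2)m(r)$, where $\gamma$ depends only on $b$, $K_2$ and universal constants.

Hence $m(r)\to0$, at a rate that depends only on $K_1$, $K_2$ and universal constants. In particular $u\in C^1$, and $\partial_tu\le1$ near $\Gamma$. A second application of Lemma \ref{lem:grad} gives \eqref{eq:class}.
\end{proof}

When $\theta=0$, Lemma \ref{lem:grad} only requires $u$ to be small. So the same radius $r$ works for all slices close to $t_0$.

We record two consequences for $u$ satisfying \eqref{eq:class}. By Lemma \ref{lem:nondeg} and the mean value theorem,
\begin{equation}\label{eq:gradlow}
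X\in\overline{\{u>0\}}\quad\Longrightarrow\quad\max_{\overline{B_r(x)}}|\nabla u(\cdot,t)|\ge c_0r .
\end{equation}
Also $\sqrt u$ is $\frac12\sqrt K$-Lipschitz in $x$. Therefore, with $\sigma_0=1/(2\sqrt K)$,
\begin{equation}\label{eq:ball}
u(X)\ge d^2\quad\Longrightarrow\quad u\ge d^2/4\ \text{ in }Q^-_{\sigma_0d}(X).
\end{equation}

\begin{lem}\label{lem:comp}
Let $u_k\in\PP_R$, with $u_k(0,0)$ bounded. Along a subsequence, $u_k$ and $\nabla u_k$ converge locally uniformly to some $u\in\PP_R$ and its gradient, and limits of free boundary points are free boundary points. If $u$ is independent of $t$, then $\partial_tu_k\to0$ locally uniformly. If $u_k\in\PP_{R_k}$ with $R_k\to\infty$, and $u_k(0,0)=0$, then the limit is a global solution.
\end{lem}
\begin{proof}
The functions $u_k$, $F_k$ and $f_k$ are locally equi-Lipschitz, and viscosity solutions are stable under uniform limits. The gradients converge in $\{u>0\}$ by interior estimates, and they are uniformly small near $\{u=0\}$ by \eqref{eq:class}. Lemma \ref{lem:nondeg} passes to the limit. If $u$ is independent of $t$, the nonnegative subsolutions $\partial_tu_k$ tend to zero in $L^1_{\rm loc}$, and Theorem \ref{thm:KS}(c) applies. In the last case $L_k\le1/R_k$, and $\partial_tu_k\le\omega(r/R_k)$ in $Q_r$.
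\end{proof}

\section{Almost positivity without convexity}\label{sec:AP}
A function $z$ defined in $\{u>0\}$ is called \emph{$\eta$-admissible} if
\begin{itemize}
\item $z-\partial_eu\in S(\eta)$ in $\{u>0\}$ for every $e\in\R^n$ with $|e|\le1$;
\item $\liminf z\ge0$ at every point of $\Gamma$.
\end{itemize}
By Proposition \ref{prop:C1}, $\partial_\xi u$ is $L(1+|e|)$-admissible for $\xi=(e,s)$. The next lemma replaces \cite[Lemmas 8.2 and 9.1]{AK}. Its third step, the fast decay of a negative part confined to a thin layer, is borrowed from De Silva and Savin's proof of the boundary Harnack inequality \cite{DS}.

\begin{lem}\label{lem:AP}
There is a universal $\eta_0>0$ such that the following holds. Let $u\in\PP_r$, and let $z$ be $(\eta_0/r)$-admissible in $Q_r$. If
\[
z\ge|\nabla u|-\eta_0r\quad\text{in }Q_r\cap\{u>0\},
\]
then $z\ge\frac12|\nabla u|$ in $Q_{r/2}\cap\{u>0\}$.
\end{lem}
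\begin{proof}
We first find a universal $b>0$ with the following property. Let $u$ be a solution satisfying \eqref{eq:class} in $Q_1^-$. Let $0<\eta\le b/4$ and $\kappa\in[\frac12,1]$, and let $z$ be $\eta$-admissible. Then
\begin{equation}\label{eq:step}
z\ge\kappa|\nabla u|-\eta\ \text{ in }Q_1^-\quad\Longrightarrow\quad z\ge\Big(\kappa-\frac\eta b\Big)|\nabla u|-\frac\eta4\ \text{ in }Q_{1/2}^- .
\end{equation}
Here and below, inequalities for $z$ are meant in $\{u>0\}$. The proof involves a small universal $\delta$, which is chosen in Step 3.

\emph{Step 1: $z$ is positive away from $\Gamma$.} Let $X\in Q^-_{3/4}$ with $u(X)\ge\delta^2$, and put $\rho=\sigma_0\delta$. By \eqref{eq:ball}, $u>0$ in $Q^-_\rho(X)$. By \eqref{eq:gradlow}, there is $y\in\overline{B_{\rho/4}(x)}$ with $|\nabla u(y,t-\rho^2/4)|\ge c_0\rho/4$. The function $z+\eta$ is nonnegative, belongs to $S(\eta)$, and is at least $c_0\rho/8$ at that point. Theorem \ref{thm:KS}(a) gives $z(X)\ge c\delta-2\eta$. With $b=c\delta/2$, we obtain
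\[
z\ge b\quad\text{in }Q^-_{3/4}\cap\{u\ge\delta^2\}.
\]

\emph{Step 2: we give up a small part of $\kappa$.} Fix $|e|\le1$, let $\vartheta=\eta/b$, and set
\[
w=z-(1-\vartheta)\kappa\,\partial_eu=\vartheta z+(1-\vartheta)(z-\kappa\,\partial_eu).
\]
Both $z$ and $z-\kappa\partial_eu$ are at least $-\eta$, so $w\ge-\eta$. In $Q^-_{3/4}\cap\{u\ge\delta^2\}$ we have $w\ge\vartheta b-\eta=0$. Extend $w^-=\max\{-w,0\}$ by zero to $\{u=0\}$. By admissibility, $w^-$ is continuous and
\[
\partial_tw^--\M^+(D^2w^-)\le\eta,\qquad0\le w^-\le\eta\qquad\text{in }Q^-_{3/4}.
\]
Moreover $w^-$ vanishes where $u\ge\delta^2$.

\emph{Step 3: $w^-$ decays.} Let $R=8\delta/\sqrt{c_0}$, and take $X$ with $u(X)>0$ and $Q_R^-(X)\subset Q^-_{3/4}$. Lemma \ref{lem:nondeg} gives $y\in\partial B_{R/4}(x)$ with $u(y,t)\ge4\delta^2$. By \eqref{eq:ball}, $w^-$ vanishes in $Q^-_{2\sigma_0\delta}(y,t)\subset Q^-_{R/2}(X)$. The ratio of this cylinder to $Q_R^-(X)$ does not depend on $\delta$. Applying Theorem \ref{thm:KS}(b) to $\sup_{Q_R^-(X)}w^--w^-$, we find
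\[
w^-(X)\le(1-\gamma)\sup_{Q_R^-(X)}w^-+\eta R^2,
\]
with $\gamma$ universal and independent of $\delta$. This also holds when $u(X)=0$. We iterate it on the cylinders $Q^-_{3/4-jR}$, for $j\le N=\lfloor1/(4R)\rfloor$, and get
\[
\sup_{Q^-_{1/2}}w^-\le\eta\big((1-\gamma)^N+R^2/\gamma\big)\le\eta/4,
\]
once $\delta$ is small. Since $e$ is arbitrary and $\kappa\le1$, this proves \eqref{eq:step}.

\emph{Step 4: iteration.} Let $\eta_0=b/8$, and fix $X\in Q_{r/2}$ with $u(X)>0$. For $k\ge0$ put
\[
r_k=2^{-k-1}r,\qquad\eta_k=2^{1-k}\eta_0,\qquad z_k(y,s)=r_k^{-1}z(x+r_ky,t+r_k^2s).
\]
Then $z_k$ is $\eta_k$-admissible for $u_k=u_{X,r_k}$, and $z_0\ge|\nabla u_0|-2\eta_0$ in $Q_1^-$. By induction, \eqref{eq:step} gives
\[
z_k\ge\kappa_k|\nabla u_k|-2^{1-k}\eta_0\ \text{ in }Q_1^-,\qquad\kappa_k=1-\frac1b\sum_{j<k}2^{1-j}\eta_0\ge\frac12 .
\]
At the origin this says that $z(X)\ge\frac12|\nabla u(X)|-2^{1-k}\eta_0r_k$. We let $k\to\infty$.
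\end{proof}

The following form covers both values of $\theta$. For a compact interval $J$, we set $J_r=\{t:\dist(t,J)\le\theta r^2\}$.

\begin{cor}\label{cor:AP}
Let $u$ solve \eqref{eq:P} with $\theta\in\{0,1\}$, and assume that $u\in\PP_r(x_0,t)$ for all $t\in J$. Let $A>0$ and $e\in\R^n$, with $Lr(1+|e|)\le\eta_0$. If
\[
A\partial_tu-\partial_eu\ge|\nabla u|-\eta_0r\quad\text{a.e.\ in }B_r(x_0)\times J_r,
\]
then $A\partial_tu-\partial_eu\ge\frac12|\nabla u|$ a.e.\ in $B_{r/2}(x_0)\times J_{r/2}$.
\end{cor}
\begin{proof}
On $\{u=0\}$ there is nothing to prove. If $\theta=1$, we apply Lemma \ref{lem:AP} in $Q_r(x_0,t)$ for each $t\in J$.

Let $\theta=0$. For a.e.\ $t\in J$, the derivative $\partial_tu(x,t)$ exists and the hypothesis holds for a.e.\ $x$. Fix such a $t$. The quotients $(u(\cdot,t+h)-u(\cdot,t))/h$, $h>0$, are locally bounded and belong to $S(0)$ in $\{u(\cdot,t)>0\}$. Along a sequence $h\to0$ they converge locally uniformly there to some $\zeta\ge0$, which equals $\partial_tu(\cdot,t)$ a.e. For every $e'\in\R^n$,
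\[
A\zeta-\partial_{e'}u=\lim\frac Ah\big(u(x,t+h)-u(x+he'/A,t)\big)\in S(L|e'|)
\]
by Lemma \ref{lem:diff}. So $A\zeta-\partial_eu$ is $L(1+|e|)$-admissible for the slice $u(\cdot,t)$, and Lemma \ref{lem:AP} applies.
\end{proof}

\section{Blow-ups that vanish on a half-space}\label{sec:bu}
By Lemma \ref{lem:comp}, blow-ups are global solutions with $0$ on their free boundary. We call
\[
U(x)=\tfrac a2(x\cdot\nu)_+^2,\qquad|\nu|=1,\quad\lambda/\Lambda\le a\le\Lambda/\lambda,
\]
a \emph{half-space profile} with normal $\nu$. It is a global solution exactly when $F(a\,\nu\otimes\nu)=f$. For each $\nu$, this equation determines one $a$, which lies in the stated range.

The idea of maximising $\partial_ev/x_n$ in the next proof comes from the study of the contact between free and fixed boundaries; see \cite{AMM,IM}.

\begin{lem}\label{lem:half}
Let $v$ be a global solution that vanishes on a half-space, with $0\in\partial\{v>0\}$. Then $v$ is a half-space profile.
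\end{lem}
\begin{proof}
After a rotation and a translation, $v=0$ in $\{x_n\le0\}$. By \eqref{eq:class}, $|\nabla v|\le\frac K2x_n$ for $x_n>0$. Fix a unit vector $e\perp e_n$, and suppose that
\[
\mu=\sup_{x_n>0}\frac{\partial_ev}{x_n}>0 .
\]
Take a maximising sequence, and move its points to $e_n$ by horizontal translations and rescalings. By Lemma \ref{lem:comp}, we obtain a global solution $w$ that vanishes in $\{x_n\le0\}$ and satisfies $\partial_ew\le\mu x_n$ for $x_n>0$, with equality at $e_n$. In particular $w(e_n)>0$.

The function $\mu x_n-\partial_ew$ belongs to $S(0)$ in $\{w>0\}$. By the strong maximum principle, it vanishes in the component of $\{w>0\}$ that contains $e_n$. Since $\nabla w=0$ on the boundary of this component, that boundary lies in $\{x_n=0\}$. Thus $\partial_ew=\mu x_n$ in the whole upper half-space. But then $w(e_n+se)=w(e_n)+\mu s$ is negative for some $s$, which is impossible.

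So $\partial_ev\le0$ for every $e\perp e_n$, and $v=v(x_n)$. On each interval where $v>0$ we have $v''=a$, and $v=v'=0$ at its left endpoint. Hence there is only one such interval, and it is unbounded. Returning to the original coordinates, in which $0\in\partial\{v>0\}$, we get the claim.
\end{proof}

\begin{lem}\label{lem:touch}
For every $\epsilon>0$ there is $\sigma=\sigma(\epsilon,n,\lambda,\Lambda)\in(0,1)$ such that the following holds. Let $u\in\PP_r(X_0)$ with $X_0\in\Gamma$, and assume that $u(\cdot,t_0)=0$ in $B_{r/2}(x_0-\frac r2\nu)$, where $|\nu|=1$. Then for each $s\le\sigma r$ there is a half-space profile $U$ with normal $\nu$ such that
\[
|u(x,t)-U(x-x_0)|\le\epsilon s^2\quad\text{in }Q_s(X_0).
\]
\end{lem}
\begin{proof}
Otherwise there are counterexamples with $s_k/r_k\to0$ and, after a rotation, a fixed $\nu$. Their rescalings by $s_k$ converge along a subsequence to a global solution that vanishes on $\{x\cdot\nu\le0\}$ and has $0$ on its free boundary. By Lemma \ref{lem:half} it is a half-space profile with normal $\nu$. This is a contradiction.
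\end{proof}

\section{Analysis of regular points}\label{sec:reg}
The proof of Theorem \ref{thm:1} rests on the following statement.

\begin{prop}\label{prop:flat}
There is a universal $\epsilon_0>0$ such that the following holds. Let $u\in\PP_2$ with $L\le\epsilon_0$, and assume that $|u-U|\le\epsilon_0$ in $Q_2$ for a half-space profile $U$ with normal $\nu$. Then
\begin{equation}\label{eq:cone}
\partial_\nu u+\partial_\zeta u\ge0\ \text{ in }Q_{1/2}\qquad\text{for all }\zeta\in\R^{n+1},\ \zeta\perp\nu,\ |\zeta|\le1 .
\end{equation}
Moreover, every point of $\Gamma\cap Q_{1/2}$ is regular, and $\Gamma$ is a $C^{1,\alpha}$ graph in the direction $\nu$ near it, with $\alpha$ universal.
\end{prop}

We first show that a cone of monotonicity is enough. This is the usual boundary Harnack argument (compare \cite{DS,RT}), with Lemma \ref{lem:AP} as the tool.

\begin{lem}\label{lem:mono}
Let $u\in\PP_1$ with $(0,0)\in\Gamma$, and assume that $|\nabla_{x,t}u|\le A\partial_nu$ near the origin, for some $A\ge1$. Then, near the origin, $\{u>0\}=\{x_n>g(x',t)\}$ with $g\in C^{1,\alpha}$ and $\alpha=\alpha(A,n,\lambda,\Lambda)>0$. In particular the origin is regular.
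\end{lem}
\begin{proof}
Constants in this proof may depend on $A$. The cone of monotonicity gives the representation with an $A$-Lipschitz function $g$. Fix a unit vector $\zeta\perp e_n$ in $\R^{n+1}$. Fix also a free boundary point near the origin, and take it as the new origin. For small $r$, let $\mu_-(r)\le\mu_+(r)$ be the best constants in
\[
\mu_-\partial_nu\le\partial_\zeta u\le\mu_+\partial_nu\quad\text{in }Q_r .
\]
They lie in $[-A,A]$. Set $o(r)=\mu_+(r)-\mu_-(r)$ and $\sigma=1/(20A)$. We claim that
\begin{equation}\label{eq:osc}
o(\sigma r/2)\le(1-c)\,o(r)+Cr .
\end{equation}
We may assume that $o=o(r)\ge C_1r$, with $C_1$ as large as we please.

The functions $z_1=\mu_+\partial_nu-\partial_\zeta u$ and $z_2=\partial_\zeta u-\mu_-\partial_nu$ are nonnegative in $Q_r$. They belong to $S(C)$ in $\{u>0\}$, and $z_1+z_2=o\,\partial_nu$. At time $-2\sigma^2r^2$ there is a free boundary point in $B_{\sigma r/2}$. By \eqref{eq:gradlow}, there is $Y\in\overline{B_{\sigma r}}\times\{-2\sigma^2r^2\}$ with $|\nabla u(Y)|\ge cr$. Hence $z_i(Y)\ge c\,o\,r$ for some $i$, say $i=1$.

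Let $X\in Q_{\sigma r}$ satisfy $|\nabla u(X)|\ge\eta_0\sigma r$. By \eqref{eq:class}, both $X$ and $Y$ lie at height at least $cr$ above the graph of $g$. Join them by interpolating linearly the coordinates $(x',x_n-g,t)$. This path stays in $Q_{r/2}$, at height at least $cr$, and takes time at least $\sigma^2r^2$. A bounded number of applications of Theorem \ref{thm:KS}(a) gives
\[
z_1(X)\ge c\,o\,r-Cr^2\ge\tfrac c2\,o\,r .
\]
Since $|\nabla u|\le Cr$ in $Q_{\sigma r}$, the function $z=C_2z_1/o$ satisfies $z\ge|\nabla u|-\eta_0\sigma r$ in all of $Q_{\sigma r}$, for a suitable $C_2$. It is $(C/o)$-admissible, and $C/o\le\eta_0/(\sigma r)$ if $C_1$ is large. Lemma \ref{lem:AP} yields $z\ge\frac12\partial_nu$ in $Q_{\sigma r/2}$. That is, $\mu_+(\sigma r/2)\le\mu_+(r)-o/(2C_2)$, which proves \eqref{eq:osc}.

It follows that $o(r)\le Cr^{2\alpha}$ for some $\alpha>0$, uniformly with respect to the centre. The derivative $-\partial_\zeta g$ takes values in $[\mu_-(r),\mu_+(r)]$ a.e.\ on the part of the graph inside $Q_r$. Thus $g\in C^{1,\alpha}$, and every blow-up at the origin vanishes on a half-space.
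\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
By Lemma \ref{lem:comp}, $\nabla_{x,t}(u-U)$ is as small as we wish in $Q_1$ when $\epsilon_0$ is small. For $\zeta$ as in \eqref{eq:cone} we have $\partial_\nu U+\partial_\zeta U=|\nabla U|$. Hence $z=\partial_\nu u+\partial_\zeta u$ satisfies $z\ge|\nabla u|-\eta_0$ in $Q_1$, and it is $3\epsilon_0$-admissible. Lemma \ref{lem:AP} gives \eqref{eq:cone}. In particular $|\nabla_{x,t}u|\le2\partial_\nu u$ in $Q_{1/2}$, and Lemma \ref{lem:mono} applies with $A=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
At a regular point, Lemma \ref{lem:half} shows that some rescaling satisfies the hypotheses of Proposition \ref{prop:flat}. When $\theta=0$, so do the rescalings of nearby slices, by continuity. This gives openness and $C^{1,\alpha}$ regularity. Every blow-up at such a point vanishes on one side of the tangent plane of $\Gamma_{t_0}$, so it is determined by Lemma \ref{lem:half}.

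For (iii), take an interior point of $\{u(\cdot,t)=0\}$ close to the given point, and the largest ball around it on which $u(\cdot,t)$ vanishes. This ball touches $\Gamma_t$, and the touching point is regular.

Assume now that $F$ and $f$ are smooth. Write the free boundary near a regular point as $x_n=g(x',t)$. Let $X_0$ be a point of this graph, with blow-up $U$. Let $Y_k\to X_0$ with $u(Y_k)>0$, and write $Y_k=X_k+(r_ke_n,0)$ with $X_k\in\Gamma$. Since $g\in C^1$, Lemmas \ref{lem:comp} and \ref{lem:half} give $u_{X_k,r_k}\to U$.

On a small closed ball around $e_n$, the function $U$ is a quadratic polynomial. By the implicit function theorem for the Dirichlet problem, the rescaled equations have smooth stationary solutions $\varphi_k$ on this ball, with $\varphi_k\to U$ smoothly. By Theorem \ref{thm:small} and interpolation, $u$ is classical near $Y_k$ and $D^2u(Y_k)\to a\,\nu\otimes\nu$. Hence $u$ is smooth in $\{u>0\}$ near the graph, and $D^2u$ and $\partial_tu$ are continuous up to it, with $\partial_{nn}u>0$.

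We conclude with the partial Legendre transform of \cite{KN}. Put $y=(x',\partial_nu)$ and $v(y,t)=x_ny_n-u(x,t)$. Then $v$ is defined in a one-sided neighbourhood in $\{y_n\ge0\}$, and $v=0$ on $\{y_n=0\}$. For $i,j<n$,
\begin{gather*}
v_t=-u_t,\qquad v_{y_n}=x_n,\\
u_{nn}=\frac1{v_{nn}},\qquad u_{in}=-\frac{v_{in}}{v_{nn}},\qquad u_{ij}=-v_{ij}+\frac{v_{in}v_{jn}}{v_{nn}} .
\end{gather*}
So $v_t$ and $D^2v$ are continuous up to $\{y_n=0\}$, and $v$ solves a smooth, uniformly parabolic equation $v_t=G(D^2v,\nabla v,y)$. The difference quotients of $v$ in $t$ and in $y'$ solve linear equations with equicontinuous coefficients and zero boundary values. The boundary $W^{2,1}_p$ estimates \cite{Lie} make $v_t$ and $\nabla v_{y_i}$ H\"older continuous for $i<n$. The equation then does the same for $v_{nn}$. By the Schauder estimates \cite{Lie}, $v$ is $C^\infty$ up to $\{y_n=0\}$. Therefore $g(x',t)=v_{y_n}(x',0,t)$ is $C^\infty$.
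\end{proof}

\section{Analysis of singular points}\label{sec:sing}
This section contains the proofs of Theorems \ref{thm:2} and \ref{thm:3} and of Corollary \ref{cor:4}. Both values of $\theta$ are allowed.

\subsection{The free boundary is a Lipschitz graph}

\begin{lem}\label{lem:lip}
Let $u$ be a strictly increasing solution of \eqref{eq:P}, and let $\bar X\in\Gamma$. There is $A_0$ such that $|\nabla u|\le A_0\partial_tu$ a.e.\ near $\bar X$. Consequently $\{u>0\}=\{t>\tau(x)\}$ near $\bar X$, where $\tau$ is $A_0$-Lipschitz.
\end{lem}
\begin{proof}
Choose $r$ and a closed interval $J$ around $\bar t$ so small that $Lr\le\eta_0$ and $u\in\PP_{2r}(\bar x,t)$ for all $t\in J$. Where $u\le\eta_0^2r^2/K$ we have $|\nabla u|\le\eta_0r$. The rest of $\overline{B_r(\bar x)}\times J_r$ lies in a compact subset of $\{u>0\}$, near which $\partial_tu\ge c>0$. So $A\partial_tu\ge|\nabla u|-\eta_0r$ a.e.\ in $B_r(\bar x)\times J_r$ for large $A$. We apply Corollary \ref{cor:AP} with $e=0$.
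\end{proof}

From now on we work in a neighbourhood of $\bar X$ in which Lemma \ref{lem:lip} and \eqref{eq:class} hold. We fix a small $R>0$ and set
\[
Z=\{x\in\overline{B_R(\bar x)}:(x,\tau(x))\in\Sigma\}.
\]
This set is compact, by Theorem \ref{thm:1}.

\subsection{Porosity of the singular set}

\begin{prop}\label{prop:por}
There is a universal $\vartheta>0$ such that, for all small $r$, every ball $B_r(x_0)$ with $x_0\in B_{2R}(\bar x)$ contains a ball of radius $\vartheta r$ disjoint from $Z$.
\end{prop}
\begin{proof}
Let $\epsilon=\epsilon_0/17$, let $\sigma$ be given by Lemma \ref{lem:touch}, and put $s=\sigma r/4$. We take $r$ so small that $Lr\le\epsilon_0$. Let $N$ be a large integer, and for $0\le i<N$ set
\[
\rho_i=\frac r2\Big(1+\frac iN\Big),\qquad t_i=\min_{\overline{B_{\rho_i}(x_0)}}\tau=\tau(x_i).
\]
Then $u(\cdot,t_i)=0$ in $B_{\rho_i}(x_0)$ and $(x_i,t_i)\in\Gamma$. By Lemma \ref{lem:nondeg}, $x_i\in\partial B_{\rho_i}(x_0)$. Let $\nu_i=(x_i-x_0)/\rho_i$. Lemma \ref{lem:touch} gives a half-space profile with normal $\nu_i$ whose translate $U_i$ to $x_i$ satisfies
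\begin{equation}\label{eq:flati}
|u(x,t)-U_i(x)|\le16\epsilon s^2\qquad\text{for }x\in B_{4s}(x_i),\ |t-t_i|\le4\theta s^2 .
\end{equation}

After scaling by $r$, the centres, normals and coefficients of the $U_i$ range in a fixed compact set. So if $N$ is a large universal number, there are $i<j$ with
\[
|x_i-x_j|\le s,\qquad|U_i-U_j|\le\epsilon s^2\ \text{ in }B_{2s}(x_i).
\]
Note that $t_j\le t_i$. Since $u$ is nondecreasing in $t$, the upper bound in \eqref{eq:flati} for $i$ and the lower bound for $j$ give
\[
|u(x,t)-U_i(x)|\le\epsilon_0s^2\qquad\text{for }x\in B_{2s}(x_i),\ \ t_j-4\theta s^2\le t\le t_i+4\theta s^2 .
\]
Thus Proposition \ref{prop:flat} applies to $u_{(x_i,t),s}$ for every $t\in[t_j,t_i]$. All free boundary points in $B_{s/2}(x_i)\times[t_j,t_i]$ are therefore regular.

Let $\ell=\min\{s/4,r/(4N)\}$ and $B=B_{\ell/2}(x_i+\ell\nu_i)$. Then $B\subset B_{s/2}(x_i)\cap B_{\rho_j}(x_0)$, and so $\tau\ge t_j$ in $B$. Also $B$ lies in the open cone with vertex $x_i$, axis $\nu_i$ and half-angle $\pi/4$. By \eqref{eq:cone}, $u(\cdot,t_i)>0$ in $B$, that is, $\tau<t_i$ in $B$. Hence $(x,\tau(x))$ is regular for every $x\in B$.
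\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Proposition \ref{prop:por} there is a universal integer $k$ with the following property: if a small cube is divided into $k^n$ equal cubes, at least one of them misses $Z$. Iterating, we get
\[
\dim_\HH Z\le\frac{\log(k^n-1)}{\log k}=:n-\vep .
\]
The function $\tau$ is Lipschitz, so the same bound holds for its graph over $Z$. By the coarea inequality \cite[2.10.25]{Fed}, for every $d>n-\vep$ we have $\HH^{d-1}(Z\cap\tau^{-1}(t))=0$ for a.e.\ $t$. The same inequality gives $\HH^{n-1}(B_R(\bar x)\cap\tau^{-1}(t))<\infty$ for a.e.\ $t$. It remains to cover $\Gamma$ by countably many such neighbourhoods.
\end{proof}

\subsection{The planar case}
Let $n=2$. We first classify global solutions. The proof is Caffarelli's convexity argument \cite{C98}, with Theorem \ref{thm:Nir} in place of the harmonicity of second derivatives. For concave operators see also \cite{CL}.

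\begin{lem}\label{lem:plane}
A global solution $v$ in $\R^2$ that has a singular point is a quadratic polynomial.
\end{lem}
\begin{proof}
By \eqref{eq:class}, \eqref{eq:ball} and Theorem \ref{thm:Nir}, $D^2v$ is bounded in $\{v>0\}$. Hence $v\in C^{1,1}$. Suppose that $\inf_{\{v>0\}}\partial_{ee}v=-m<0$ for some $e$. Take a minimising sequence $x_k$, and rescale around $x_k$ by $\sqrt{v(x_k)}$. In the limit we get a global solution $w$ with $w(0)=1$ and $\partial_{ee}w\ge-m$ in $\{w>0\}$, with equality at $0$. By the strong minimum principle, $s\mapsto w(se)$ is a concave parabola for as long as it is positive. So it reaches zero with non-zero slope, which contradicts \eqref{eq:class}. Thus $v$ is convex.

Suppose that $\{v=0\}$ contains a ball centred at $q$, and let $p$ be a free boundary point. By convexity, $\partial_ev\ge0$ near $p$ for all $e$ close to $p-q$. Then $p$ is regular by Lemma \ref{lem:mono}. Since $v$ has a singular point, the convex set $\{v=0\}$ must therefore have empty interior, and so it has measure zero. The $C^{1,1}$ function $v$ then solves $F(D^2v)=f$ a.e., and hence in the viscosity sense, in $\R^2$. It grows at most quadratically, so the $C^{2,\alpha}$ estimate on large balls shows that $D^2v$ is constant.
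\end{proof}

By Proposition \ref{prop:flat}, if rescalings centred at singular points converge to a global solution, then the origin is a singular point of the limit. So every such limit is a quadratic polynomial. This proves the first assertion of Theorem \ref{thm:3}.

Let now $u$ be strictly increasing. For $x\in Z$, let $J(x,r)$ be the convex hull of $\tau(Z\cap\overline{B_r(x)})$, and set
\[
D(x,r)=B_r(x)\times\{t:\dist(t,J(x,r))\le\theta r^2\}.
\]
Then $D(y,\rho)\subset D(x,r)$ whenever $B_\rho(y)\subset B_r(x)$. We will use the following remark. Suppose that $y,y'\in Z\cap B_r(x)$ are distinct, $e=(y'-y)/|y'-y|$, and $|\partial_eu|\le A\partial_tu$ a.e.\ in $D(x,r)$. Then
\begin{equation}\label{eq:slope}
|\tau(y')-\tau(y)|\le A|y'-y| .
\end{equation}
Indeed, if for instance $\tau(y')>\tau(y)+A|y'-y|$, then for small $h>0$ the function $u$ is nondecreasing on the segment from $(y,\tau(y)+h)$ to $(y',\tau(y'))$. But it is positive at the first point and zero at the second.

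\begin{lem}\label{lem:thin}
For every $\epsilon>0$ there is $\rho_\epsilon>0$ such that the following holds. Let $x,y\in Z$ with $0<\rho=|y-x|\le\rho_\epsilon$, and let $e=(y-x)/\rho$. If $|\nabla u|\le A\partial_tu$ a.e.\ in $D(x,40\rho)$, then
\[
|\partial_eu|\le\epsilon A\partial_tu\quad\text{a.e.\ in }D(x,20\rho).
\]
\end{lem}
\begin{proof}
We claim that $\rho^{-1}\sup_{D(x,40\rho)}|\partial_eu|\to0$ as $\rho\to0$, uniformly in $x$ and $y$. Take sequences $x_k,y_k$ with $\rho_k\to0$ and $e_k\to e$. Let $t_k^-\le t_k^+$ be the endpoints of $J(x_k,40\rho_k)$. They are the times of two singular points, which lie at distance at most $40\rho_k$ from $x_k$. By Lemmas \ref{lem:comp} and \ref{lem:plane}, along a subsequence,
\[
\rho_k^{-2}u\big(x_k+\rho_k\,\cdot\,,\ t_k^\pm\pm\theta(40\rho_k)^2\big)\to v^\pm .
\]
Here $0\le v^-\le v^+$ are quadratic polynomials that solve the same equation, and $v^+$ vanishes somewhere. By the strong maximum principle, $v^-=v^+=:v$.

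By monotonicity in $t$, the rescaled slices at all intermediate times converge to $v$. By Lemma \ref{lem:comp}, so do their gradients. Taking the times $\tau(x_k)$ and $\tau(y_k)$, we find $v(0)=v(e)=0$. Since $v$ is a nonnegative quadratic polynomial, $\partial_ev\equiv0$. This proves the claim.

For small $\rho$ we thus have
\[
A\partial_tu\pm\epsilon^{-1}\partial_eu\ge|\nabla u|-40\eta_0\rho\quad\text{a.e.\ in }D(x,40\rho),
\]
and also $40L\rho(1+\epsilon^{-1})\le\eta_0$. Corollary \ref{cor:AP} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
It remains to show that $\tau(Z)$ has Lebesgue measure zero. Lemma \ref{lem:thin} with $A=A_0$, together with \eqref{eq:slope}, gives $|\tau(x)-\tau(y)|=o(|x-y|)$ uniformly on $Z$. Consequently,
\begin{equation}\label{eq:null}
|\tau(E)|=0\quad\text{for every }E\subset Z\text{ with }\HH^1(E)<\infty .
\end{equation}

Let $\epsilon>0$ be a small numerical constant. Call a triple $(x_0,r,A)$ \emph{good} if $x_0\in Z$, $0<r\le\rho_\epsilon$, $A>0$, and $|\nabla u|\le A\partial_tu$ a.e.\ in $D(x_0,2r)$. Define
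\[
m=\sup\Big\{\frac{|\tau(Z\cap\overline{B_r(x_0)})|}{Ar}:(x_0,r,A)\text{ good}\Big\}.
\]
By \eqref{eq:slope}, $m\le2$. For $\rho_\epsilon$ small, all triples $(x_0,r,A_0)$ with $x_0\in Z$ and $r\le\rho_\epsilon$ are good. So it suffices to prove that $m=0$.

Fix a good triple. Cover $Z\cap\overline{B_r(x_0)}$ by a bounded number of compact subsets $E$, each of diameter at most $r/40$. Consider one of them, with diameter $\rho>0$. Let $x,\tilde x\in E$ realise the diameter, and put $e=(\tilde x-x)/\rho$. By Lemma \ref{lem:thin},
\begin{equation}\label{eq:first}
|\partial_eu|\le\epsilon A\partial_tu\quad\text{a.e.\ in }D(x,20\rho).
\end{equation}
For $y\in E$ let
\[
r(y)=\max\Big\{|y'-y|:\ y'\in E,\ |(y'-y)\cdot e|\le\tfrac1{\sqrt2}|y'-y|\Big\}\le\rho .
\]
The set $E_0=\{y\in E:r(y)=0\}$ lies in a Lipschitz graph over the line $\R e$. By \eqref{eq:null}, $|\tau(E_0)|=0$.

By Vitali's lemma, there are points $y_i\in E\setminus E_0$, with $r_i=r(y_i)$, such that the balls $\overline{B_{r_i}(y_i)}$ are disjoint and the balls $\overline{B_{5r_i}(y_i)}$ cover $E\setminus E_0$. For $i\ne j$ we have $|y_i-y_j|>r_i+r_j$. The definition of $r_i$ then gives $|(y_i-y_j)\cdot e|>(r_i+r_j)/\sqrt2$. So the intervals with centres $y_i\cdot e$ and half-lengths $r_i/\sqrt2$ are disjoint, and
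\[
\sum_ir_i\le3\rho .
\]

For each $i$ there is a point of $E$ at distance $r_i$ from $y_i$, in a direction $e_i$ with $|e_i\cdot e|\le1/\sqrt2$. Since $D(y_i,40r_i)\subset D(x_0,2r)$, Lemma \ref{lem:thin} gives $|\partial_{e_i}u|\le\epsilon A\partial_tu$ a.e.\ in $D(y_i,20r_i)$. The inequality \eqref{eq:first} holds in $D(y_i,10r_i)\subset D(x,20\rho)$. As $e$ and $e_i$ are uniformly transversal in the plane,
\[
|\nabla u|\le C\epsilon A\,\partial_tu\quad\text{a.e.\ in }D(y_i,10r_i).
\]
Thus $(y_i,5r_i,C\epsilon A)$ is good, and
\[
|\tau(E)|\le\sum_im\cdot C\epsilon A\cdot5r_i\le C\epsilon\,mAr .
\]
Summing over the sets $E$ and taking the supremum over good triples, we obtain $m\le C\epsilon m$ with a numerical constant $C$. For $\epsilon<1/C$ this forces $m=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:4}]
Let $u(x,t)=u^t(x)$. By comparison, $z_h=(u^{t+h}-u^t)/h$ takes values in $[0,1]$ for $h>0$. So $u$ solves \eqref{eq:P} with $\theta=0$, and we only need to check that it is strictly increasing.

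Let $u(x_0,t_0)>0$. By the maximum principle, the component of $\{u^{t_0}>0\}$ that contains $x_0$ reaches $\partial\Omega$. Hence, for all $t$ near $t_0$, the function $u^t$ is positive in a fixed strip along $\partial\Omega$, and in a fixed neighbourhood of a path from this strip to $x_0$. On these sets $z_h\in S(0)$, and $z_h=1$ on $\partial\Omega$. A barrier at the boundary and the Harnack inequality along the path give $z_h\ge c>0$ near $x_0$, uniformly in $t$ and $h$. Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3} now apply.
\end{proof}

\end{document}
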